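# Almost everywhere regularity for Lagrangian phase equations below the critical phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every continuous viscosity solution of the special Lagrangian equation in dimension three has a gradient of locally bounded variation and is real analytic outside a closed set of measure zero. No convexity is assumed and the phase is arbitrary. The same holds at phase zero in dimension four. For the subcritical deformed Hermitian–Yang–Mills equation on a threefold, the complex Hessian of a continuous viscosity solution is a measure, and Hölder continuous solutions are smooth outside a closed null set. In every dimension and for every phase we prove an interior area estimate for classical solutions and deduce a compactness theorem.

## 1. Introduction

A weak solution of a geometric equation is useful to the extent that a smooth object can be recovered from it. Viscosity theory produces weak solutions from ellipticity alone. Their regularity is usually obtained from one of two further properties: uniform ellipticity, or a convex cone of admissible Hessians. The second property also underlies pluripotential theory, since it makes the Hessian a measure.

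A basic equation that may have neither property is

$$F(Hu):=\sum_{j=1}^n\arctan\lambda_j(Hu)=h. \tag{1}$$

Here $Hu$ is the real Hessian on $\mathbb R^n$ or the complex Hessian $(u_{j\bar k})$ on $\mathbb C^n$. For constant $h$, the real equation says that the graph of $Du$ is special Lagrangian [HL1]. The complex one is the deformed Hermitian–Yang–Mills equation [JY]. The phase is called subcritical if $|h|<(n-2)\pi/2$.

Outside the subcritical range the level sets of $F$ are convex, and real solutions with constant phase are analytic [WY2]. The supercritical complex Dirichlet problem was solved in the smooth category by Collins, Picard and Wu [CPW], and in the viscosity sense by Dinew, Do and Tô [DDT]. The latter paper is our starting point. It proposes to use viscosity methods to build a pluripotential theory for operators that lack one.

For subcritical phases viscosity solutions still exist [HL2, CP], but they can be singular already in $\mathbb R^3$ [NV, WY1]. Mooney and Savin [MS] found one whose gradient jumps across a surface and whose gradient graph is not minimal. Fan, Li and Wang [FLW] showed that the oscillation of a solution controls none of its Hölder norms. The positive results carry extra hypotheses. Li and Wei [LW] prove a Lipschitz estimate in $\mathbb R^3$ for solutions of small height. Fan [Fa] treats semiconvex $W^{2,1}$ solutions in $\mathbb R^3$. Bhattacharya, Orriols and Skorobogatova [BOS] obtain sharp partial regularity for $C^{1,1}$ solutions. To our knowledge, it was not known whether a general subcritical viscosity solution is smooth near even one point.

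Our main result, Theorem 2, settles this in dimension three. *A continuous viscosity solution in $\mathbb R^3$ with smooth subcritical phase has $Du\in BV_{loc}$ and is smooth outside a closed set of measure zero.* The same holds in $\mathbb R^4$ for $h=0$. *On a Hermitian threefold, $dd^cu$ has measure coefficients, and $u$ is smooth outside a closed null set if it is Hölder continuous.* This applies to the subcritical Dirichlet problem with Hölder boundary data (Corollary 1). By [MS], $BV$ cannot be improved to $W^{1,1}$, and the singular set can have codimension one.

In all dimensions and phases we prove a Chern–Levine–Nirenberg inequality that needs no positivity of the Hessian (Theorem 3). *The area of a special Lagrangian gradient graph is bounded in the interior by any Hölder norm of its potential.* Hölder limits of classical solutions are therefore pluripotential solutions in the complex case. In the real case they are analytic outside a closed set of dimension at most $n-1$ (Corollary 2).

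Several of the tools are borrowed. Combining second order differentiability with Savin's theorem [Sa] is the strategy of [ASS] for uniformly elliptic equations and of [SY] for $\sigma_2=1$. The difficulty here is the differentiability itself. Approximating a nonconvex equation by equations with $W^{2,p}$ solutions is an idea of Krylov [Kr]. Integration by parts bounds the area for critical and supercritical phases in [WY2], where the integrands have a sign. The induction in Theorem 3 is related to Fu's uniqueness theorem for Lagrangian cycles [Fu].

We do not settle partial regularity for general viscosity solutions in the remaining cases with $n\ge4$. We also do not know whether Hölder continuity is needed in the complex case.

Section 2 contains the linear algebra, the viscosity tools and a maximum principle. Section 3 shows that the Hessian is a measure. Section 4 proves the main theorem and applies it to the Dirichlet problem. Section 5 deals with arbitrary dimensions.

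## 2. Preliminaries

We work in $\mathbb K^n$, where $\mathbb K$ is $\mathbb R$ or $\mathbb C$. Put $\kappa=\dim_{\mathbb R}\mathbb K$ and $d=\kappa n$. The unit ball is $B$, and $\varrho=\frac\kappa2(|x|^2-1)$. Thus $H\varrho=I$ and $\operatorname{tr}Hu=\kappa^{-2}\Delta u$. We write $dd^c=i\partial\bar\partial$.

### 2.1 Linear algebra

Let $X$ be a symmetric or Hermitian matrix. We denote its eigenvalues by $\lambda_1\le\dots\le\lambda_n$, their elementary symmetric functions by $\sigma_k(X)$, and its Hilbert–Schmidt norm by $|X|$. The function $F$ is odd, bounded and Lipschitz, and $F(X)<F(Y)$ if $X<Y$. Moreover

$$\det(I+iX)=V(X)e^{iF(X)},\qquad V(X):=\prod_j(1+\lambda_j^2)^{1/2}\ge|X|. \tag{2}$$

Until Section 5, the pair $(n,\theta)$ satisfies

$$n=3,\ \ 0\le\theta<\pi/2,\qquad\text{or}\qquad n=4,\ \ \theta=0. \tag{3}$$

**Lemma 1.** *There are $c,C>0$, depending only on $\theta$, such that*
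$$c|X|\le C-\sigma_2(X)$$
*whenever $\operatorname{tr}X\ge0$ and $F(X)\le\theta$, or $\operatorname{tr}X\le0$ and $F(X)\ge-\theta$.*

*Proof.* By symmetry we consider the first alternative. Since $\operatorname{tr}X\ge0$, both $|X+tI|$ and $\sigma_2(X+tI)$ increase for $t\ge0$. It therefore suffices to prove the inequality for all $X$ with $F(X)=\theta$.

If $n=3$, the real part of (2) gives $1-\sigma_2(X)=V(X)\cos\theta\ge|X|\cos\theta$.

If $n=4$ and $F(X)=0$, we may change the sign of $X$ so that $\lambda_4\ge|\lambda_1|$. Set $\beta_j=\arctan\lambda_j$ and $\beta=(\beta_3+\beta_4)/2$. From $3\beta_3+\beta_4\ge0$ we get $\beta\ge\beta_4/3\ge0$. As $\beta_1+\beta_2=-2\beta$,
$$-(\lambda_1+\lambda_2)=\frac{2\sin2\beta}{\cos2\beta+\cos(\beta_1-\beta_2)}\ge2\tan\beta .$$
Also $\lambda_3\le\tan\beta$, so $\lambda_1+\lambda_2+\lambda_3\le-\tan(\beta_4/3)$. Since $|\beta_1+\beta_2+\beta_3|<\pi/2$, formula (2) gives $\sigma_2(\lambda_1,\lambda_2,\lambda_3)<1$. Hence
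$$\sigma_2(X)\le1-\lambda_4\tan(\beta_4/3).$$
The claim follows because $|X|\le2\lambda_4$. ∎

**Lemma 2.** (a) *If $F(X)\ge-\theta$, then $\lambda_{n-1}(X)\ge-\Lambda$, where $\Lambda$ depends only on $\theta$.*

(b) *If $|S-I|\le1/2$, then $|F(S^*(X+Y)S)-F(X)|\le C(|S-I|+|Y|)$, where $C$ depends only on $n$.*

*Proof.* For (a), note that $(n-1)\arctan\lambda_{n-1}>-\theta-\pi/2$. For (b), the min-max principle shows that conjugation by $S$ multiplies each eigenvalue by a factor $1+O(|S-I|)$. It remains to use $|\lambda\arctan'\lambda|\le1/2$ and the Lipschitz property of $F$. ∎

### 2.2 Viscosity sub- and supersolutions

Let $G(x,s,X)$ be continuous and nondecreasing in $X$. An upper semicontinuous function $u$ satisfies $G[u]\ge0$ if $G(x,q(x),Hq(x))\ge0$ whenever $q\in C^2$ touches $u$ from above at $x$. Supersolutions are defined with tests from below, and a solution is both. No admissibility condition is imposed.

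Since $Hq$ is a monotone linear function of $D^2q$, the real theory of [CIL] applies over both fields. We use its theorem on sums, Perron's method and half-relaxed limits.

We also use the following *strict comparison principle* ([DDT, §3.1], or [CIL, Theorem 3.2]). Suppose that $G$ is nonincreasing in $s$, and uniformly continuous in $x$, uniformly with respect to $(s,X)$. If $G[u]\ge\delta>0$ and $G[v]\le0$ in a bounded domain, and $u\le v$ on its boundary, then $u\le v$ inside.

Finally we recall *Savin's theorem* [Sa, Theorem 1.1]. Let $G(M,y)$ be continuous for real symmetric $M$ and $y\in B$, and nondecreasing in $M$, with $G(0,y)=0$. Suppose that on $\{|M|\le1\}$ it is uniformly elliptic and bounded in $C^2$. Then there is $\varepsilon_0>0$, depending only on $d$ and these bounds, such that any viscosity solution of $G(D^2w,y)=0$ with $|w|\le\varepsilon_0$ is $C^{2,\gamma}$ in $B_{1/2}$ for some $\gamma>0$.

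### 2.3 An Aleksandrov–Bakelman–Pucci estimate for Hausdorff content

Put $m=2\kappa$. Let $\mathcal H(S)$ be the infimum of $\sum r_i^m$ over countable covers of $S$ by balls of radii $r_i$.

**Lemma 3.** *Let $w\in C(\bar B)$ satisfy $\lambda_{n-1}(Hw)\ge0$ in the viscosity sense. If $w\le2$ and $w(0)\ge1$, then $\mathcal H(\{w>1/2\}\cap B)\ge c_0$, where $c_0=c_0(n)>0$.*

*Proof.* Let $v(x)=\sup_{y\in\bar B}(w(y)-|x-y|^2/\varepsilon)$. For small $\varepsilon$, this function is semiconvex and satisfies the same differential inequality in $B_{3/4}$. Also $w\le v\le\min(2,w+1/4)$.

Let $A$ be the compact set of points at which $v(x)-8|x-a|^2$ attains its maximum over $\bar B$ for some $|a|\le1/8$. Each such maximum is at least $7/8$. Hence $A\subset\bar B_{1/2}\cap\{w>1/2\}$.

At points of $A$ the function $v$ is touched from both sides by paraboloids of fixed opening. So $a=a(x)=x-Dv(x)/16$ is a Lipschitz map from $A$ onto $\bar B_{1/8}$. Adding the maximality inequalities at two points gives
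$$\langle a(x)-a(x'),x-x'\rangle\ge0. \tag{4}$$

At almost every point of $A$, the differential of $a$ is $M=I-D^2v/16\ge0$. At such a point $Hv\ge0$ on a subspace $P$ of dimension two over $\mathbb K$. The real trace of $M$ on $P$ is thus at most $m=\dim_{\mathbb R}P$. The $m$ smallest eigenvalues of $M$ therefore have sum at most $m$ and product at most $1$. It follows that
$$\det M\le r^{m-d}\det(I+rM)\qquad\text{for all }r>0 .$$

By (4), the map $x\mapsto x+ra(x)$ is injective on $A$. It sends $A\cap B_r(y)$ into $B_{2r}(y)$. The area formula gives
$$\int_{A\cap B_r(y)}\det M\le r^{m-d}|B_{2r}|=Cr^m .$$
On the other hand $\int_A\det M\ge|B_{1/8}|$. Summing over a cover of $A$ finishes the proof. ∎

For a function $w$ on a set $U$, define
$$N(w,U)=\sup_{t>0}\,t^{1/2}\,\mathcal H(\{w>t\}\cap U).$$

**Lemma 4.** *If $w\in C(\bar B_\rho(y))$ satisfies $\lambda_{n-1}(Hw)\ge-\Lambda$ in the viscosity sense, with $\Lambda\ge0$, then*
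$$w(y)\le\Lambda\rho^2+C\rho^{-2m}N(w,B_\rho(y))^2 .$$

*Proof.* By scaling we take $B_\rho(y)=B$. Replacing $w$ by $w+\Lambda\varrho\le w$, we may assume that $\Lambda=0$. We may also assume that $w(0)>0$.

Let $(1-|x|)^{2m}w(x)$ attain its maximum $K\ge w(0)$ at $x_1$. Set $t=w(x_1)$ and $s=\gamma(1-|x_1|)$, where $\gamma\in(0,1)$ satisfies $(1-\gamma)^{-2m}=2$. Then $w\le2t$ on $\bar B_s(x_1)$. Lemma 3 gives
$$N(w,B)\ge(t/2)^{1/2}c_0s^m=cK^{1/2}.\qquad∎$$

## 3. The Hessian of a viscosity solution

Convolution does not preserve (1). We regularize instead by vanishing viscosity. The approximating functions need not have phase close to $h$, but their error has the sign permitted by Lemma 1.

### 3.1 An integral inequality

Write $T(X)=(\operatorname{tr}X)I-X$, so that
$$\sigma_2(X+Y)=\sigma_2(X)+\operatorname{tr}(T(X)Y)+\tfrac12\operatorname{tr}(T(Y)Y).$$
For smooth $f$, the matrix field $T(Hf)$ is divergence free. The next lemma is a version of Reilly's formula.

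**Lemma 5.** *If $\varphi\in C^\infty(\bar B)$, $v\in W^{2,2}(B)$ and $v=\varphi$ on $\partial B$, then*
$$\int_B\sigma_2(Hv)\ge-C\|\varphi\|_{C^2}^2 .$$

*Proof.* By density we may assume that $w=v-\varphi$ is smooth. Let $\nu$ be the outer normal, and let $\operatorname{tr}'$ be the trace on its orthogonal complement over $\mathbb K$. Since $w=0$ on $\partial B$, the divergence theorem gives
$$\int_B\operatorname{tr}(T(Hf)Hw)=\kappa^{-2}\int_{\partial B}w_\nu\operatorname{tr}'Hf .$$
Writing $w$ as a smooth multiple of $\varrho$, we find $\operatorname{tr}'Hw=(n-1)w_\nu/\kappa$ on $\partial B$. Hence
$$\int_B\sigma_2(Hv)=\int_B\sigma_2(H\varphi)+\kappa^{-2}\int_{\partial B}\Big(w_\nu\operatorname{tr}'H\varphi+\frac{n-1}{2\kappa}w_\nu^2\Big).$$
Now complete the square. ∎

### 3.2 The mass estimate

**Theorem 1.** *Assume (3). Let $u\in C(\bar B)$ satisfy $-\theta\le F(Hu)\le\theta$ in the viscosity sense. Then the distribution $Hu$ is a matrix of finite measures on $B_{1/2}$. Its mass is bounded in terms of $\theta$ and of the supremum norm and modulus of continuity of $u|_{\partial B}$.*

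*Proof.* Choose $\eta>0$ so small that, after changing $c$ and $C$,
$$c|Y+tI|\le C-\sigma_2(Y+tI) \tag{5}$$
for $|t|\le\eta$ and every $Y$ satisfying the hypothesis of Lemma 1. This is possible because $|\sigma_2(Y+tI)-\sigma_2(Y)|\le C\eta(1+|Y|)$.

Fix a smooth $\psi\ge0$ with $\psi=0$ on $\bar B_{1/2}$ and $\psi=1$ on $\partial B$. Fix $\tau>0$ with $\tau|H\psi|<\eta$ on $\bar B$. Then choose $\varphi\in C^\infty(\bar B)$ with $|\varphi-u|\le\tau$ on $\partial B$.

*Step 1: the approximating problem.* For $\varepsilon>0$ let
$$b_\varepsilon(x,s)=\max\{-1,\min\{1,(s-u(x))/\varepsilon\}\}.$$
Consider the problem
$$\varepsilon\operatorname{tr}Y+F(Y)=\theta\,b_\varepsilon(x,v)\ \text{ in }B,\qquad v=\varphi\ \text{ on }\partial B, \tag{6}$$
where $Y=Hv-\eta\,b_\varepsilon(x,v)I$.

The strict comparison principle applies to this operator. Adding $t\varrho$ to a subsolution makes it strict by $n\varepsilon t$, so comparison holds. For a large constant $A$, independent of $\varepsilon$, the function $\varphi+A\varrho$ is a subsolution and $\varphi-A\varrho$ is a supersolution. Perron's method gives a continuous solution $v_\varepsilon$ between them.

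Since $F$ is bounded, $|\Delta v_\varepsilon|\le C(1+1/\varepsilon)$ in the viscosity sense, and hence in distributions. Thus $v_\varepsilon\in W^{2,p}(B)$ for all finite $p$. In particular $v_\varepsilon$ is twice differentiable almost everywhere, and (6) holds at those points.

By (6), $F(Y)\le\theta$ where $\operatorname{tr}Y\ge0$, and $F(Y)\ge-\theta$ where $\operatorname{tr}Y\le0$. So (5) and Lemma 5 give
$$c\int_B|Hv_\varepsilon|\le\int_B\big(C-\sigma_2(Hv_\varepsilon)\big)\le C'(1+\|\varphi\|_{C^2}^2). \tag{7}$$

*Step 2: the limit equals $u$ on $\bar B_{1/2}$.* Let $\bar v$ be the upper half-relaxed limit of $v_\varepsilon$ as $\varepsilon\to0$. The barriers show that $\bar v=\varphi$ on $\partial B$.

If $x_\varepsilon\to x$ and $v_\varepsilon(x_\varepsilon)\to\bar v(x)>u(x)$, then $b_\varepsilon(x_\varepsilon,v_\varepsilon(x_\varepsilon))=1$ for small $\varepsilon$. The usual stability argument therefore gives
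$$F(H\bar v-\eta I)\ge\theta$$
in the viscosity sense at every point where $\bar v>u$.

Suppose that $\bar v-(u+\tau\psi)$ has a positive maximum. It cannot be attained on $\partial B$. The theorem on sums then provides a point $y$ and matrices $X\le Z$ with
$$F(X-\eta I)\ge\theta\ge F(Z-\tau H\psi(y)).$$
This is impossible, because $X-\eta I<Z-\tau H\psi(y)$. Hence $\bar v\le u+\tau\psi$.

In the same way, the lower half-relaxed limit is at least $u-\tau\psi$. So $v_\varepsilon\to u$ uniformly on $\bar B_{1/2}$, and the theorem follows from (7). ∎

**Remark.** One can now define $\sigma_2(Hu)$ in the manner of Bedford and Taylor, by
$$\langle\sigma_2(Hu),\zeta\rangle=\tfrac12\int u\operatorname{tr}(T(H\zeta)Hu).$$
This distribution is the limit of $\sigma_2(Hv_\varepsilon)$, so it is a measure satisfying $c|Hu|\le C-\sigma_2(Hu)$. If $n=3$, then $V(Hu)\cos\theta\le1-\sigma_2(Hu)$ wherever $u$ is smooth. Thus in $\mathbb R^3$ the smooth part of the gradient graph has finite area over compact subsets of the domain.

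## 4. Almost everywhere regularity

### 4.1 Approximation by quadratic polynomials

Theorem 1 gives second order expansions in $L^1$, while Savin's theorem requires uniform ones. In this subsection $u$ is continuous and, in the viscosity sense,
$$\lambda_{n-1}(Hu)\ge-\Lambda,\qquad\lambda_{n-1}(H(-u))\ge-\Lambda. \tag{8}$$
Subtracting a quadratic polynomial changes only the constant $\Lambda$.

**Proposition 1.** *Let $\mathbb K=\mathbb R$ and $n\in\{3,4\}$. If (8) holds and $D^2u$ is a measure, then $u$ is twice differentiable almost everywhere.*

*Proof.* Since $Du\in BV_{loc}$, for almost every $x$ there is a quadratic polynomial $q$ such that $w=u-q$ satisfies
$$\delta(r):=r^{-n}|D^2w|(B_{3r}(x))+r^{-n-2}\int_{B_{3r}(x)}(|w|+r|Dw|)\longrightarrow0$$
as $r\to0$; see [EG, Chapter 6].

Here $m=2$. We use the inequality of Adams [Ad],
$$t\,\mathcal H(\{|f|>t\})\le C\|D^{n-2}f\|_{L^1},\qquad f\in C_c^\infty(\mathbb R^n).$$
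Apply it to mollifications of $\zeta w$, where $\zeta$ is a standard cutoff between $B_{2r}(x)$ and $B_{3r}(x)$. These converge uniformly, so
$$t\,\mathcal H(\{|w|>t\}\cap B_{2r}(x))\le C\delta(r)r^4 .$$
The same content is also at most $4r^2$. Thus $N(\pm w,B_{2r}(x))^2\le C\delta(r)r^6$.

For $0<\varepsilon<1$, Lemma 4 with $\rho=\varepsilon r$ gives
$$r^{-2}\sup_{B_r(x)}|w|\le C\varepsilon^2+C\varepsilon^{-4}\delta(r).$$
Let $r\to0$ and then $\varepsilon\to0$. ∎

In $\mathbb C^3$ the full real Hessian is not controlled, and the corresponding estimate loses a logarithm. We recover this loss by averaging over scales.

**Proposition 2.** *Let $\mathbb K=\mathbb C$ and $n=3$. Suppose that $u\in C^\alpha_{loc}$ for some $\alpha\in(0,1)$, that (8) holds, and that $\Delta u$ is a measure. Then for almost every $x$ there is a quadratic polynomial $q_x$ with*
$$\liminf_{r\to0}\,r^{-2}\sup_{B_r(x)}|u-q_x|=0. \tag{9}$$

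*Proof.* Now $d=6$ and $m=4$. A vector field whose divergence and curl are measures is $L^1$-differentiable almost everywhere [ABC]. Apply this to $Du$ and use Poincaré's inequality. For almost every $x$ we obtain a quadratic polynomial $q_x$ with $q_x(x)=u(x)$ and
$$\int_{B_r(x)}|u-q_x|=o(r^8). \tag{10}$$

By the theorems of Egorov and Lusin, it suffices to prove (9) almost everywhere on a compact set $E$ with the following properties. The limit (10) is uniform on $E$. The coefficients of $q_x$ are bounded on $E$. Finally, $|\Delta u|(B_r(x))\le Cr^6$ for $x\in E$ and $r\le r_0$. Constants below may depend on $u$ and $E$.

*Step 1. For $x\in E$ and small $r$,*
$$\sup_{B_r(x)}|u-q_x|\le Cr^2\log(1/r). \tag{11}$$

Let $w=u-q_x$. For $y\in B_{2r}(x)$, let $w_s(y)$ be the mean of $w$ over $B_s(y)$. Then $|w_r(y)|\le Cr^2$ by (10). For $s_0=r^{2/\alpha}$, Hölder continuity gives $|w(y)-w_{s_0}(y)|\le Cr^2$. By Green's formula,
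$$|\partial_sw_s(y)|\le Cs^{-5}|\Delta w|(B_s(y)).$$
Integrating from $s_0$ to $r$, we get
$$|w(y)|\le Cr^2+C\log(1/r)\sup_{s\le r}s^{-4}|\Delta w|(B_s(y)).$$

By Vitali's covering lemma, the set of $y\in B_{2r}(x)$ where this supremum exceeds $\tau$ has content at most $Cr^6/\tau$. Therefore
$$\mathcal H(\{|w|>t\}\cap B_{2r}(x))\le C\min\{r^4,\ t^{-1}r^6\log(1/r)\}.$$
So $N(\pm w,B_{2r}(x))^2\le Cr^{10}\log(1/r)$. Lemma 4 with $\rho=r$ proves (11).

*Step 2. Covering the set where the error is large.* Decompose the complement of $E$ into Whitney cubes $Q$, whose diameters $s_Q$ satisfy
$$s_Q\le\operatorname{dist}(Q,E)\le4s_Q .$$
We keep only the cubes smaller than a fixed small constant, so that $\sum s_Q^6<\infty$. If $y\in Q$ and $x'$ is a point of $E$ nearest to $y$, then (11) gives
$$|u(y)-q_{x'}(y)|\le a_Q:=C_1s_Q^2\log(1/s_Q).$$

Fix $\varepsilon\in(0,1)$. By (10) and the equivalence of norms on quadratic polynomials, for all small $r$ we have
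$$\sup_{B_{2r}(x)}|q_x-q_{x'}|\le\varepsilon r^2\qquad\text{if }x,x'\in E,\ |x-x'|\le4r .$$
Put $w_\pm=\pm(u-q_x)-2\varepsilon r^2$. For $t>0$, the set $\{w_\pm>t\}\cap B_{2r}(x)$ misses $E$. It is covered by the cubes that meet $B_{2r}(x)$ and have $a_Q>t+\varepsilon r^2$. Consequently $N(w_\pm,B_{2r}(x))\le r^5G_r(x)$, where
$$G_r(x)=r^{-5}\sum_{\substack{Q\cap B_{2r}(x)\ne\emptyset\\ a_Q>\varepsilon r^2}}a_Q^{1/2}s_Q^4 .$$
Lemma 4 with $\rho=\sqrt\varepsilon\,r$ yields
$$r^{-2}\sup_{B_r(x)}|u-q_x|\le C\varepsilon+C\varepsilon^{-4}G_r(x)^2, \tag{12}$$
with $C$ independent of $\varepsilon$.

*Step 3. Summation over scales.* A cube occurring in $G_r(x)$ has $s_Q\le2r$. A given cube therefore occurs for a set of points $x\in E$ of measure at most $Cr^6$. The condition $a_Q>\varepsilon4^{-k}$, with $k\ge1$, forces $k\ge c_\varepsilon\log(1/s_Q)$. Hence
$$\begin{aligned}
\sum_{k\ge1}\frac1k\int_EG_{2^{-k}}
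&\le C\sum_Qa_Q^{1/2}s_Q^4\sum_{k\ge1:\ \varepsilon4^{-k}<a_Q}\frac{2^{-k}}k\\
&\le C_\varepsilon\sum_Q\frac{a_Qs_Q^4}{\log(1/s_Q)}=C_\varepsilon C_1\sum_Qs_Q^6<\infty .
\end{aligned}$$
The harmonic series diverges, so $\liminf_kG_{2^{-k}}(x)=0$ for almost every $x\in E$. By (12), the left side of (9) is at most $C\varepsilon$ almost everywhere on $E$. Let $\varepsilon\to0$ along a sequence. ∎

### 4.2 The main theorem

**Theorem 2.** *Let $u$ be a continuous viscosity solution of one of the following equations.*

(a) *$F(D^2u)=h$ on an open subset of $\mathbb R^3$, where $h$ is smooth and $|h|<\pi/2$.*

(b) *$F(D^2u)=0$ on an open subset of $\mathbb R^4$.*

(c) *$\sum_j\arctan\lambda_j\big(\omega^{-1}(\chi+dd^cu)\big)=h$ on a complex threefold. Here $\omega$ is a smooth Hermitian metric, $\chi$ is a smooth real $(1,1)$-form, $h$ is smooth and $|h|<\pi/2$.*

*Then $Hu$ has measure coefficients. Assume moreover, in case (c) only, that $u$ is locally Hölder continuous. Then $u$ is smooth outside a relatively closed set of Lebesgue measure zero. It is real analytic outside this set if the data are.*

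*Proof.* The assertions are local. In case (c), choose coordinates in which $\omega$ is Euclidean at the centre. Add a quadratic polynomial to $u$ so that $\chi$ vanishes there. By Lemma 2(b), on a small ball we have $|F(Hu)|\le\theta$ in the viscosity sense, for some $\theta<\pi/2$. The same is clear in case (a), and in case (b) it holds with $\theta=0$.

This condition is invariant under $u\mapsto r^{-2}u(r\,\cdot)$. Theorem 1 thus shows that $Hu$ is a measure. Lemma 2(a) gives (8). By Propositions 1 and 2, at almost every $x$ there is a quadratic polynomial $q$ satisfying (9). We show that $u$ is smooth near each such point.

Write the equation as $\mathcal F(x,Hu)=0$. The functions $w_r(y)=r^{-2}(u-q)(x+ry)$ solve
$$\mathcal F(x+ry,\,Hq+Hw_r)=0\quad\text{in }B. \tag{13}$$
They tend uniformly to zero along a sequence $r_j\to0$. By stability, $\mathcal F(x,Hq)=0$.

The linearization of (13) at $r=0$, $w=0$ is a uniformly elliptic operator with constant coefficients and no lower order terms. For small $r$, the implicit function theorem therefore gives solutions $f_r$ of (13) that vanish on $\partial B$ and tend to zero in $C^{4,1/2}(\bar B)$.

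The equation satisfied by $w_r-f_r$ meets the hypotheses of Savin's theorem with bounds independent of $r$. Taking $r=r_j$ small, we conclude that $u$ is $C^{2,\gamma}$ near $x$. Smoothness and analyticity follow from classical elliptic regularity. The set of points near which $u$ is smooth is open, so its complement is a closed null set. ∎

Together with [WY2], case (a) covers every constant phase in $\mathbb R^3$.

### 4.3 The Dirichlet problem

The next result is a subcritical counterpart of [DDT, §6]. Its new content is the interior smoothness.

**Corollary 1.** *Let $\Omega\subset\mathbb C^3$ be a bounded smooth strictly pseudoconvex domain. Let $h\in C^\infty(\bar\Omega)$ satisfy $|h|<\pi/2$, and let $\varphi$ be Hölder continuous on $\partial\Omega$. Then the problem*
$$F(Hu)=h\ \text{ in }\Omega,\qquad u=\varphi\ \text{ on }\partial\Omega$$
*has a unique continuous viscosity solution. It is Hölder continuous on $\bar\Omega$ and smooth outside a closed null set.*

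*Proof.* Put $\theta=\max|h|$ and fix $\theta'\in(\theta,\pi/2)$. By Lemma 2(a), the middle eigenvalue is bounded on $\{|F|\le\theta'\}$. Hence
$$F(X+tI)\ge\min\{F(X),\theta\}+ct\qquad\text{if }F(X)\ge-\theta,\ 0\le t\le1. \tag{14}$$
So subsolutions can be made strict, and comparison holds.

For some $\alpha\in(0,1)$ there are plurisubharmonic functions $\psi_\pm\in C^\alpha(\bar\Omega)$ with boundary values $\pm\varphi$ [BT]. Let $\rho$ be a strictly plurisubharmonic defining function of $\Omega$. For large $A$, the function $\psi_++A\rho$ is a subsolution and $-\psi_--A\rho$ is a supersolution. Perron's method gives the solution $u$ between them.

Choose $R$ with $\Omega\subset B_R$. By (14), for small $a\in\mathbb C^3$ the function
$$u(z+a)+C|a|(|z|^2-R^2)-C|a|^\alpha$$
is a subsolution on $\Omega\cap(\Omega-a)$. The barriers show that it is at most $u$ on the boundary of that set. Comparison now gives $u\in C^\alpha(\bar\Omega)$, and Theorem 2 applies. ∎

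## 5. Pluripotential estimates in arbitrary dimension

From now on $n\ge2$ is arbitrary. In the real case, $V(Hu)$ is the area element of the gradient graph. Over either field, $V(Hu)$ bounds every minor of $Hu$.

### 5.1 A Chern–Levine–Nirenberg inequality

**Theorem 3.** *Let $\Theta\in\mathbb R$, $0\le\theta<\pi/2$ and $0<\alpha\le1$. If $u\in C^2(B)$ satisfies $|F(Hu)-\Theta|\le\theta$, then*
$$\int_{B_{1/2}}V(Hu)\le C\big(1+\|u\|_{C^{0,\alpha}(B)}\big)^p,$$
*where $C=C(n,\alpha,\theta)$ and $p=p(n,\alpha)$.*

*Proof.* We prove the complex estimate on $B_{3/4}$. The real estimate follows by applying it to $4u(\operatorname{Re}z)$.

Set $M=1+\|u\|_{C^{0,\alpha}}$, $T_k=(dd^cu)^k$ and $J(r)=\int_{B_r}V(Hu)$. Let $r\le7/8$ and $0<\varepsilon\le1$. We claim that every smooth $(n-k,n-k)$-form $\Psi$ supported in $B_r$ satisfies
$$\Big|\int\Psi\wedge T_k\Big|\le\|\Psi\|_{C^{2k}}\big(\varepsilon J(r)+C_k(M/\varepsilon)^{p_k}\big), \tag{15}$$
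where $C_k$ and $p_k$ depend only on $n$ and $\alpha$.

This is clear for $k=0$. For $k\ge1$, let $u_s$ be the mollification of $u$ at scale $s<1/8$. Since $T_k=dd^c(uT_{k-1})$,
$$\int\Psi\wedge T_k=\int(u-u_s)\,dd^c\Psi\wedge T_{k-1}+\int u_s\,dd^c\Psi\wedge T_{k-1}.$$
The first term is bounded by $CMs^\alpha\|\Psi\|_{C^{2k}}J(r)$. Choose $s^\alpha=\varepsilon/(C_*M)$, with $C_*$ so large that this is at most $\frac\varepsilon2\|\Psi\|_{C^{2k}}J(r)$.

For the second term, note that
$$\|u_s\,dd^c\Psi\|_{C^{2k-2}}\le CMs^{-2k}\|\Psi\|_{C^{2k}}.$$
Apply the induction hypothesis to this form, with $\varepsilon s^{2k}/(2CM)$ in place of $\varepsilon$. This proves (15).

Now let $3/4\le r'<r\le7/8$, and let $\zeta$ be a standard cutoff between $B_{r'}$ and $B_r$. By (2) and (15),
$$\begin{aligned}
J(r')\cos\theta&\le\int\zeta\operatorname{Re}\big(e^{-i\Theta}\det(I+iHu)\big)\\
&\le\frac C{(r-r')^{2n}}\big(\varepsilon J(r)+(M/\varepsilon)^p\big).
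\end{aligned}$$
Taking $\varepsilon$ to be a small multiple of $(r-r')^{2n}$, we obtain
$$J(r')\le\tfrac12J(r)+CM^p(r-r')^{-L},\qquad L=2n(p+1).$$
Iterate along $r_j=7/8-\gamma^j/8$, where $\gamma<1$ and $\gamma^L>1/2$. Since $J(7/8)$ is finite, we get $J(3/4)\le CM^p$. ∎

**Remark.** For subcritical phases the Hölder norm cannot be replaced by the supremum norm. By the monotonicity formula, an area bound for a minimal gradient graph implies an interior gradient bound. The examples of [FLW] rule out such a bound in terms of the oscillation.

### 5.2 Limits of classical solutions

**Corollary 2.** *Let $u_j\in C^2(\Omega)$ be bounded in $C^\alpha_{loc}$ and converge locally uniformly to $u$. Suppose that $F(Hu_j)$ converges uniformly to a constant $\Theta$.*

(a) *If $\Omega\subset\mathbb C^n$, the recursion $(dd^cu)^k=dd^c(u\,(dd^cu)^{k-1})$ defines currents with measure coefficients. They are the limits of $(dd^cu_j)^k$. With $\omega=dd^c|z|^2$,*
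$$\operatorname{Im}\big(e^{-i\Theta}(\omega+i\,dd^cu)^n\big)=0 .$$

(b) *If $\Omega\subset\mathbb R^n$, a subsequence of the gradient graphs converges to a special Lagrangian integral cycle in $\Omega\times\mathbb R^n$. The function $u$ is real analytic outside a relatively closed set of Hausdorff dimension at most $n-1$.*

*Proof.* (a) By Theorem 3, the currents $(dd^cu_j)^k$ have locally bounded masses. If $(dd^cu_j)^{k-1}$ converges weakly, then so does its product with the uniformly convergent sequence $u_j$. This proves the first two assertions by induction. The equation follows from
$$\big|\operatorname{Im}\big(e^{-i\Theta}\det(I+iHu_j)\big)\big|\le V(Hu_j)\,|F(Hu_j)-\Theta| .$$

(b) By Theorem 3, the graphs have uniformly bounded area over compact subsets of $\Omega$. The Federer–Fleming compactness theorem gives a subsequential limit $\Gamma$, which is a locally integral cycle. By (2) and lower semicontinuity of mass, $\Gamma$ is calibrated by $\operatorname{Re}(e^{-i\Theta}dz_1\wedge\dots\wedge dz_n)$. In particular it is area minimizing.

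The sequence $Du_j$ is bounded in $W^{1,1}_{loc}$, so it converges to $Du$ in $L^1_{loc}$. Hence
$$\Gamma(f\,dx_1\wedge\dots\wedge dx_n)=\int f(x,Du(x))\,dx\qquad\text{for }f\in C_c(\Omega\times\mathbb R^n). \tag{16}$$

The mass of $\Gamma$ is finite over compact subsets of $\Omega$. The lower mass bound for balls given by the monotonicity formula then shows that the projection $P:\operatorname{spt}\Gamma\to\Omega$ is proper.

Let $\Sigma$ consist of the singular points of $\Gamma$ and the regular points at which $dP$ is not invertible. This set is closed, so $P(\Sigma)$ is closed in $\Omega$. The singular points have dimension at most $n-2$ by Almgren's theorem [Al]. The critical values of a smooth map between $n$-manifolds have dimension at most $n-1$ [Fe, 3.4.3]. Thus $\dim P(\Sigma)\le n-1$.

Over a small ball disjoint from $P(\Sigma)$, the current $\Gamma$ is a finite union of disjoint smooth graphs with nonzero multiplicities. By (16) there is exactly one, and it is the graph of $Du$. So $u$ is smooth on this ball. It solves (1) with $h=\Theta$ by stability, and is therefore analytic. ∎
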